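\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\TT}{\mathbf T}
\newcommand{\PP}{\mathbf P}
\newcommand{\bG}{\widehat{\mathbf G}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ssc}{{\mathrm{sc}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\ab}{{\mathrm{ab}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\kb}{{\bar\kappa}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\smallskip\noindent\textit{Proof.}\ }

\begin{document}

\title[Parahoric subgroups and the Rost invariant]
{Abelianization of parahoric subgroups,\\
and the Rost invariant over $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a $p$-adic curve. We prove that the torsors under an
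absolutely almost simple, simply connected $F$-group are classified by their Rost
invariants, provided that the outer Galois action and the Tits algebras of the group
are tamely ramified. This covers all groups of types $G_2$, $F_4$, $E_8$ for every $p$,
and all exceptional groups for $p\ge5$. We also prove, for every $p$, that all
simply connected semisimple $F$-groups have weak approximation at the closed points
of the curve.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a finite extension of $\Q_p$, let $X$ be a smooth projective geometrically
connected curve over $k$, and set $F=k(X)$. An absolutely almost simple, simply
connected $F$-group $G$ has a Rost invariant
\[
r_G\colon H^1(F,G)\to H^3(F,\Q/\Z(2)).
\]
One would like to know whether $r_G$ has trivial kernel; see [CTPS], \S5, and the
introduction to [PS]. One would also like to know whether $G(F)$ is dense in
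$\prod_v G(F_v)$, where $v$ runs over the closed points of $X$; see [Tia].
For anisotropic groups of exceptional type, neither question can be approached
through hermitian forms.

We approach them through abelianization. Borovoi [Bo1] studies the Galois cohomology
of a reductive group $M$ by replacing the crossed module $M^\ssc\to M$ with a
quasi-isomorphic abelian complex. For $M=G$ this complex is acyclic and gives
nothing. However, over a completion of $F$ the group $G$ has parahoric subgroups, whose
reductive quotients $M$ are usually not simply connected. Their crossed modules
turn out to be quasi-isomorphic to complexes of the very special form
\[
\Gm\longrightarrow (\text{a quasi-trivial torus}).
\]
The term $\Gm$ is responsible for the Rost invariant, and the quasi-trivial torus
controls $R$-equivalence.

In Section 1 we derive the consequences of abelianization that we need. In Section 2
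we construct the above complexes, and prove that the Rost invariant has trivial kernel
over certain complete discretely valued fields. In Section 3 we show that
$R$-equivalence is trivial on tamely split simply connected groups over
two-dimensional local fields. From this we deduce in Section 4

\para{Theorem A}(Theorem 4.2) \textit{For every $p$, every simply connected semisimple
$F$-group $G$, and every finite set $\Sigma$ of closed points of $X$, the group
$G(F)$ is dense in $\prod_{v\in\Sigma}G(F_v)$.}

\medskip
A valuation of $F$ is \textit{divisorial} if it is defined by a point of codimension one
on a regular projective model of $X$ over the integers of $k$. We call an absolutely
almost simple $F$-group \textit{tame} if, for every divisorial $v$, it is of inner type
and has split Tits algebras over the maximal tamely ramified extension $F_v^\tr$ of
$F_v$. In Section 5 we prove

\para{Theorem B}(Theorem 5.4) \textit{If $G$ is a tame, absolutely almost simple, simply
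connected $F$-group, then $r_G$ is injective. In particular, $r_G$ is injective for
all such groups of type $G_2$, $F_4$ or $E_8$ when $p$ is arbitrary, of type $E_7$ when
$p\ne2$, and of type $E_6$ or $D_4$ when $p\ne2,3$; in these cases tameness is automatic.}

\medskip
Thus, for example, a group of type $E_8$ over $\Q_2(t)$ is determined up to isomorphism
by a single cohomology class of degree $3$.

\medskip
\noindent\textit{Remarks}\quad
(1) The kernel of $r_G$ was known to be trivial for quasi-split groups not of type $E_8$,
and for the split group of type $E_8$ when $p>5$ ([CTPS], 5.3 and 5.5; see also [HS], \S6).
For classical groups in good residue characteristic it was treated by Hu [Hu],
Preeti [Pr], Parimala, Preeti and Suresh [PPS], and Parimala and Suresh [PS].
By twisting, injectivity for a split group amounts to triviality of the kernel for all
its twists by torsors, the anisotropic ones included.
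For Theorem A in the quasi-split case see [Tia], and for results in type $A$ see [HT].

(2) We do not decide whether $r_G$ is injective when $G$ is not tame. Among the
exceptional groups this leaves some groups of type $E_7$ for $p=2$, and some of types
$E_6$ and $D_4$ for $p=2,3$.

(3) The proof of Theorem B passes through the local-global principle of [CTPS],
Conjecture 2, which we prove for tame groups in 5.3. This step uses the patching method
of Harbater, Hartmann and Krashen [HH], [HHK]. Its plan follows that of Gille and
Parimala [GP], who treated flag varieties when $p$ does not divide the order of the
automorphism group of the root system.

(4) Several other ideas are borrowed. Gille [Gi1] computed residues of the Rost invariant
of split groups by Bruhat--Tits theory. The extensions in 2.2 are due to Brylinski and
Deligne [BD], and Proposition 2.3 is the analogue of a familiar property of affine
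Kac--Moody groups. The class $\beta$ of 1.2 and 2.5 is modelled on the abelianized
second cohomology of [Bo2]. The description of parahoric subgroups by invariants
in 3.2 is well known in residue characteristic $0$; cf.\ [BS]. Modifications of torsors on
$\PP^1$, used in 4.1, appear in work on the Grothendieck--Serre conjecture [FP].
The use of the surface $ab=u$ in 5.2 comes from [AHH].

\section*{1\quad Abelianization and quasi-trivial extensions}

\para{1.1}\textit{Notation.}\quad
Reductive groups are connected. Let $\kappa$ be a field, $\kb$ a separable closure, and
$\Gamma=\operatorname{Gal}(\kb/\kappa)$. For a finite $\Gamma$-set $J$ we denote by $\TT_J$
the quasi-trivial torus with cocharacter group $\Z^J$.

Let $M$ be a reductive $\kappa$-group with a maximal torus $T$. The quasi-isomorphism
$(T^\ssc\to T)\to(M^\ssc\to M)$ gives the abelianization maps
\[
\ab^i\colon H^i(\kappa,M)\to H^i_\ab(\kappa,M)=\mathbf H^i(\kappa,T^\ssc\to T)\qquad(i=0,1).
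\]
In positive characteristic they are defined using the flat topology.

We call $\kappa$ \textit{arithmetic} if it is a non-archimedean local field or a global
function field. For such a field $\ab^1$ is bijective for every $M$. This rests on theorems
of Kneser, Bruhat--Tits, Harder and Douai; see [Bo1], 4.2.3, in characteristic $0$, and
[GA], \S5, in general.

\para{1.2}\textit{The class $\beta$.}\quad
Let $B\subset M_\kb$ be a Borel subgroup. Choose a locally constant family
$g_\gamma\in M(\kb)$, $\gamma\in\Gamma$, with $g_\gamma\,\gamma(B)\,g_\gamma^{-1}=B$. The maps
$\operatorname{Int}(g_\gamma)\circ\gamma$ define a $\kappa$-form of $B/R_u(B)$, the \textit{Cartan torus} of $M$.
The elements
\[
g_\gamma\cdot\gamma(g_\tau)\cdot g_{\gamma\tau}^{-1}\in B(\kb)
\]
project to a $2$-cocycle with values in this torus. Its class $\beta(M)$ does not depend on
the choices. We may take the $g_\gamma$ to come from $M^\ssc(\kb)$, so $\beta(M)$ is the image
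of $\beta(M^\ssc)$.

If $H$ is simply connected and semisimple, with Dynkin diagram $J$, then the simple
coroots identify its Cartan torus with $\TT_J$. For a $\Gamma$-stable subset $I\subset J$ we write
$\beta_I(H)$ for the component of $\beta(H)$ in $H^2(\kappa,\TT_I)$.

\para{1.3 Lemma.}\textit{If $\kappa$ is arithmetic and $\beta_I(H)=0$, then $H$ has a parabolic
$\kappa$-subgroup whose Levi quotient has diagram $J\smallsetminus I$.}

\pf Write $H$ as the twist of a quasi-split group $H_0$ by $a\in H^1(\kappa,H_0^\ad)$. Let
$T^\ad$ be a maximal torus of a Borel $\kappa$-subgroup of $H_0^\ad$, and let $L\supset T^\ad$
be the standard Levi subgroup with diagram $J\smallsetminus I$. The exact sequence of complexes
\[
1\to(\TT_{J\smallsetminus I}\to T^\ad)\to(\TT_J\to T^\ad)\to(\TT_I\to1)\to1
\]
gives an exact sequence
\[
H^1_\ab(\kappa,L)\to H^1_\ab(\kappa,H_0^\ad)\to H^2(\kappa,\TT_I).
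\]
The middle group is $H^2(\kappa,Z(H_0))$. Up to sign, $\ab^1(a)$ is the Tits class of $H$,
and its image in $H^2(\kappa,\TT_J)$ is $\beta(H)$. Hence $\ab^1(a)$ comes from
$H^1_\ab(\kappa,L)$. Since $\ab^1$ is surjective for $L$ and injective for $H_0^\ad$, the class $a$
comes from $H^1(\kappa,L)$. Twisting the standard parabolic subgroup gives the result.\qed

\para{1.4 Corollary.}(i) \textit{If $\kappa$ is arithmetic and $H$ is anisotropic, then
$\beta_I(H)\ne0$ for every $\Gamma$-orbit $I\subset J$.}

(ii) \textit{If $\kappa$ is a non-archimedean local field, then $\kappa^\times$ is generated by the
norms from the finite separable extensions over which $H$ is quasi-split.}

\pf Part (i) is immediate. For (ii), note that $\beta(H)$ is a finite family of Brauer classes
of finite extensions of $\kappa$. By local class field theory there is an integer $N$ such
that every separable extension of degree $N$ kills $\beta(H)$, and therefore makes $H$
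quasi-split. The norms from the unramified extension of degree $N$ include all units.
Those from a totally ramified one include a uniformizer.\qed

\para{1.5}\textit{Quasi-trivial extensions.}\quad
A central extension $1\to\Gm\to\widehat M\to M\to1$ is called \textit{quasi-trivial} if
$\widehat M$ is quasi-trivial in the sense of [CT]: its derived group is $M^\ssc$, and
$\widehat M/M^\ssc\simeq\TT_I$ for some $\Gamma$-set $I$. Such an extension gives
quasi-isomorphisms of crossed modules
\[
(M^\ssc\to M)\longleftarrow(M^\ssc\times\Gm\to\widehat M)\longrightarrow(\Gm\to\TT_I).
\]
In particular, one computes $\ab^0$ by lifting a point of $M$ to $\widehat M$ and projecting
it to $\TT_I$. If $\kappa$ is arithmetic, then by 1.1 and Hilbert's Theorem 90
\begin{equation}
H^1(\kappa,\widehat M)=H^1(\kappa,\TT_I)=1.\tag{1.5.1}
\end{equation}

\section*{2\quad Parahoric subgroups and the Rost kernel}

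In Sections 2 and 3, $K$ is a complete discretely valued field of characteristic $0$, with
valuation ring $O$, uniformizer $t$ and residue field $\kappa$. The field $\kappa$ may be
imperfect. We denote by $\breve K$ and $K^\tr$ the maximal unramified and the maximal tamely
ramified extension, and by $\breve O$ the valuation ring of $\breve K$. Thus
$\Gamma=\operatorname{Gal}(\breve K/K)$. Let $G$ be an absolutely almost simple, simply connected
$K$-group which \textit{splits over $K^\tr$}.

\para{2.1}\textit{The building.}\quad
The group $G$ is quasi-split over $\breve K$ by [Gi4], so Bruhat--Tits theory applies.
We use the following facts from [BT], 4.6, 5.1 and 5.2.

Let $\Delta$ be the affine Dynkin diagram of $G_{\breve K}$. Every facet $f$ of the building of
$G(\breve K)$ has a type $J\subsetneq\Delta$, alcoves having type $\emptyset$. The group $G(\breve K)$
preserves types and is transitive on the facets of each type. The stabilizer of $f$ is
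$\cG_f(\breve O)$, where $\cG_f$ is a smooth affine model of $G$ with connected fibers. Its
special fiber is an extension of a reductive group $M_f$, with diagram $J$, by a split
unipotent group.

The group $\Gamma$ acts on the building and on $\Delta$, and it stabilizes some facet. If $f$ is
$\Gamma$-stable, then $\cG_f$ and $M_f$ are defined over $O$ and $\kappa$. If $f$ is maximal among the
stable facets, then $M_f^\ssc$ is anisotropic. The groups $\cG_f(O)$, for stable $f$,
generate $G(K)$.

\para{2.2}\textit{The central extension.}\quad
Let $Q$ be the Weyl-invariant quadratic form on the absolute coroot lattice that takes the
value $1$ on short coroots, and let $(\ ,\ )$ be its polar form. By [BD], 4.7, the form $Q$
defines a central extension $\widetilde G$ of $G$ by the Zariski sheaf $\mathcal K_2$, unique up to a
unique isomorphism. For cocharacters $y,y'$ of a split torus, the commutator of lifts of
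$y(a)$ and $y'(a')$ is $\{a,a'\}^{(y,y')}$ ([BD], 3.14). Pushing out $\widetilde G(\breve K)$ by the tame
symbol, we get a $\Gamma$-equivariant central extension
\[
1\to\kb^\times\to\bG\to G(\breve K)\to1.
\]

Let $\cG$ be a smooth affine group scheme over $O$ or $\breve O$ whose generic fiber maps to $G$.
Taking residues of $\widetilde G$ gives a central extension of the special fiber of $\cG$ by $\Gm$
([BD], 12.11). It is functorial in $\cG$, and its pull-back to $\cG(\breve O)$ is the pull-back
of $\bG$. The local triviality needed for this construction follows from the Gersten resolution
for $\mathcal K_2$ on smooth schemes over a discrete valuation ring [Bl].

For $\cG=\cG_f$ the extension splits uniquely over the unipotent radical. It therefore comes
from a central extension
\[
1\to\Gm\to\widehat M_f\to M_f\to1.
\]
For an alcove $C$ the group $\widehat M_C$ is a torus. If $f$ is a face of $C$, then $C$ defines a
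Borel subgroup of $\widehat M_f$ whose maximal torus quotient is $\widehat M_C$. The face of type $\{i\}$
thus gives a root $\alpha_i$ and a coroot $\hat\alpha_i^\vee\in X_*(\widehat M_C)$. If $f$ has type $J$, the
simple coroots of $\widehat M_f$ are the $\hat\alpha_i^\vee$ with $i\in J$.

\para{2.3 Proposition.}\textit{The coroots $\hat\alpha_i^\vee$, $i\in\Delta$, form a basis of
$Y=X_*(\widehat M_C)$.}

\pf We work over $\breve K$. Let $S$ be a maximal split torus whose apartment contains $C$,
and let $T=Z_G(S)$. By functoriality, $\widehat M_C$ is the extension attached to the split
$\breve O$-torus with generic fiber $S$. So we have an exact sequence
\[
0\to\Z\to Y\to X_*(S)\to0,
\]
on which $N_G(S)(\breve K)$ acts. We regard roots and the form $(\ ,\ )$ as defined on $Y$ too.

An element $z\in T(\breve K)$ translates the apartment by a vector $\nu(z)\in X_*(S)\otimes\Q$.
We claim that it acts on $Y$ by
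\begin{equation}
y\longmapsto y\pm(\nu(z),y),\tag{2.3.1}
\end{equation}
where the sign depends only on conventions. For $z\in S(\breve K)$ this is the commutator
formula. If $\nu(z)=0$, then $z\in\cG_C(\breve O)$, and it acts trivially because $\widehat M_C$ is
commutative. In general some power of $z$ is a product of elements of these two kinds.
The claim follows, since $\operatorname{Hom}(X_*(S),\Z)$ is torsion free.

Let $e\le3$ be the degree of the splitting field of $G$ over $\breve K$. There is a special vertex
$x_0$ of $C$ with $M_{x_0}$ simply connected. If $e=1$, take a hyperspecial vertex. In the types
${}^2A_{2n-1}$, ${}^2A_{2n}$, ${}^2D_{n+1}$, ${}^2E_6$, ${}^3D_4$, take a special vertex with quotient
$\mathrm{Sp}_{2n}$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_{2n+1}$, $F_4$, $G_2$, respectively. Let $0\in\Delta$ label the
wall of $C$ opposite to $x_0$. Then $1\in\Z$ and the $\hat\alpha_i^\vee$ with $i\ne0$ form a basis of $Y$.

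Since $x_0$ is special, it lies on a wall parallel to the wall $0$, and no parallel wall lies
between the two. Let $d$ be the perpendicular vector joining them. The wall through $x_0$
belongs to a root $b=-m\alpha_0$ of $M_{x_0}$, where $m=2$ in type ${}^2A_{2n}$ and $m=1$ otherwise.
Its coroot $\hat b^\vee\in Y$ is an integral combination of the $\hat\alpha_i^\vee$ with $i\neq0$. The element
\[
N=\hat\alpha_0^\vee+m\hat b^\vee
\]
lies in $\Z$, and it suffices to prove that $N=\pm1$.

The product of the reflections in the two walls acts on $Y$ by $y\mapsto y+\alpha_0(y)N$. It is
represented by some $z\in T(\breve K)$ with $\nu(z)=\pm2d$. Applying (2.3.1) to $y=\hat\alpha_0^\vee$, we get
$N=\pm(\alpha_0^\vee,d)$. There are three cases.
\begin{itemize}
\item If $e=1$, then $\alpha_0$ is a long root. So $(\alpha_0^\vee,\cdot)=\alpha_0$, and $\alpha_0(d)=\pm1$.
\item If $e>1$ and the type is not ${}^2A_{2n}$, then $\alpha_0$ is a short relative root, and
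$\alpha_0^\vee$ is a sum of $e$ conjugate absolute coroots. So $(\alpha_0^\vee,\cdot)=e\alpha_0$, and
$\alpha_0(d)=\pm1/e$.
\item In type ${}^2A_{2n}$ the root $\alpha_0$ is multipliable, and $\alpha_0^\vee$ is twice the absolute
coroot $(2\alpha_0)^\vee$. So $(\alpha_0^\vee,\cdot)=4\alpha_0$, and $\alpha_0(d)=\pm1/4$.
\end{itemize}
In each case $N=\pm1$.\qed

\para{2.4 Corollary.}\textit{Let $f$ be a $\Gamma$-stable facet of type $J$. Then the Cartan torus of
$\widehat M_f$ is $\TT_\Delta$, and the extension $\widehat M_f$ is quasi-trivial, with
$\widehat M_f/M_f^\ssc=\TT_{\Delta\smallsetminus J}$. Hence the crossed module $M_f^\ssc\to M_f$ is
quasi-isomorphic to $\Gm\to\TT_{\Delta\smallsetminus J}$.}

\pf The basis in 2.3 is canonically attached to $C$. It is therefore compatible with the
actions of $G(\breve K)$ and of $\Gamma$ on the set of alcoves. This identifies the Cartan torus.
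The coroot lattice is the direct summand $\Z^J$ of $\Z^\Delta$, which gives the rest.\qed

\para{2.5}\textit{The class $\beta$ of the building.}\quad
Fix an alcove $C$, and choose a locally constant family $g_\gamma\in\bG$ with $g_\gamma\gamma(C)=C$.
The stabilizer of $C$ in $\bG$ maps onto $\widehat M_C(\kb)=\TT_\Delta(\kb)$. As in 1.2, the elements
$g_\gamma\gamma(g_\tau)g_{\gamma\tau}^{-1}$ define a class
\[
\hat\beta(G)\in H^2(\kappa,\TT_\Delta),
\]
independent of the choices. Its \textit{support} is the union of the $\Gamma$-orbits in $\Delta$ on
which it has a non-zero component.

\para{2.5.1 Lemma.}\textit{If $\kappa$ is arithmetic, then the type $J$ of a maximal $\Gamma$-stable
facet $f$ is the support of $\hat\beta(G)$.}

\pf Take $C$ with $f$ as a face, and take the $g_\gamma$ above $\cG_f(\breve O)$. This shows that
$\hat\beta(G)=\beta(\widehat M_f)$, which is the image of $\beta(M_f^\ssc)$ under $\TT_J\hookrightarrow\TT_\Delta$. Since
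$M_f^\ssc$ is anisotropic, Corollary 1.4(i) applies.\qed

\para{2.6 Lemma.}\textit{Let $L/K$ be a finite Galois extension, and let $z$ be a cocycle of
$\operatorname{Gal}(L/K)$ in $G(L)$ with $r_G(z)=0$. Then $z$ lifts to a cocycle in $\widetilde G(L)$.}

\pf Let $E$ be the torsor defined by $z$. We use the construction of the Rost invariant in
[EKLV], Appendix B. One has $H^0(G_L,\mathcal K_2)=K_2(L)$ and
$H^1(G_L,\mathcal K_2)=H^1(G_{\bar K},\mathcal K_2)=\Z$, generated by the class of $\widetilde G$. There is
an exact sequence
\[
H^1(E,\mathcal K_2)\to H^1(E_{\bar K},\mathcal K_2)=\Z\to H^3(K,\Q/\Z(2)),
\]
in which the generator maps to $\pm r_G(z)$. Hence there is a $\mathcal K_2$-torsor on $E$ which
becomes isomorphic to $\widetilde G_L$ on $E_L=G_L$.

Its descent datum consists of semilinear automorphisms of the $\mathcal K_2$-torsor $\widetilde G_L$
covering the maps $g\mapsto z_\gamma\gamma(g)$. For any lift $\tilde z_\gamma$ of $z_\gamma$, the map
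$\tilde g\mapsto\tilde z_\gamma\gamma(\tilde g)$ is another such automorphism. The two differ by an element of
$H^0(G_L,\mathcal K_2)=K_2(L)$, so they agree for exactly one lift. These lifts form a cocycle.\qed

\para{2.7 Theorem.}\textit{Assume that $\kappa$ is arithmetic. Let $\xi\in H^1(K,G)$ be a class such
that the twisted group $G'={}_\xi G$ also splits over $K^\tr$. If $r_G(\xi)=0$, then $\xi=1$.}

\pf Both $G$ and $G'$ are quasi-split over $\breve K$. So over $\breve K$ the class $\xi$ comes from a Borel
subgroup, and it is trivial because the maximal torus of that subgroup is quasi-trivial.
Thus $\xi$ is given by a cocycle $z$ of $\Gamma$ in $G(\breve K)$. By Lemma 2.6, $z$ lifts to a cocycle
$\hat z$ in $\bG$.

The group $G'$ has the same building and the same group $\bG$ as $G$, with the action of $\Gamma$
twisted by $\hat z$. The action on $\Delta$ is unchanged. If the family $g_\gamma$ computes $\hat\beta(G)$,
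then $g_\gamma\hat z_\gamma^{-1}$ computes $\hat\beta(G')$. The two $2$-cocycles coincide, because $\hat z$ is a
cocycle. By Lemma 2.5.1, maximal stable facets $f$ and $f'$ for the two actions have the
same type.

Replacing $\hat z$ by a cohomologous cocycle, we may assume that $f'=f$. Then $z$ takes values
in $\cG_f(\breve O)$. Its image in $M_f(\kb)$ lifts, by means of $\hat z$, to a cocycle in $\widehat M_f(\kb)$.
That cocycle is trivial by 2.4 and (1.5.1). As the unipotent radical is split, the $\cG_f$-torsor
defined by $z$ has a $\kappa$-point. By Hensel's lemma it has an $O$-point.\qed

\section*{3\quad $R$-equivalence}

For a reductive $K$-group $H$, let $RH(K)$ be the group of elements that are $R$-equivalent
to $1$; we call them \textit{$R$-trivial}. They are the values $\gamma(0)$, where $\gamma\in H(K(x))$ is
regular at $0$ and $\infty$, and $\gamma(\infty)=1$. The subgroup $RH(K)$ is normal. It is open, because
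$H$ is unirational and $\operatorname{char}K=0$.

\para{3.1}\textit{Equivariant lifting.}\quad
Let $D$ be a diagonalizable group scheme, not necessarily smooth, acting on a ring $A$.
This means that $A$ is graded by the characters of $D$. Let $\mathfrak m$ be a homogeneous maximal
ideal such that $D$ acts trivially on $A/\mathfrak m$. Assume that each homogeneous component of $A$
is separated and complete in the $\mathfrak m$-adic topology.

\para{3.1.1 Lemma.}\textit{Let $V$ be a smooth affine $A$-scheme with a compatible action of $D$.
Then every $D$-fixed point of $V(A/\mathfrak m)$ lifts to a $D$-invariant section of $V$.}

\pf The lifts of an invariant section from $A/\mathfrak m^j$ to $A/\mathfrak m^{j+1}$ form a torsor under a
$D$-module. Since $D$-modules have no higher cohomology, there is an invariant lift.
One then passes to the limit in each homogeneous component.\qed

\smallskip
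Applying this to schemes of isomorphisms, we get two consequences.

(a) Equivariant torsors under an equivariant smooth affine $A$-group are isomorphic if their
fibers at $\mathfrak m$ are equivariantly isomorphic.

(b) If $A^D$ is a complete noetherian local ring, then every equivariant semisimple $A$-group
is the base change of a semisimple $A^D$-group $H$ with an action of $D$. Indeed, the fiber at
$\mathfrak m$ lifts to a semisimple $A^D$-group $H$, and the homomorphism from $D$ to the smooth affine
group $\operatorname{Aut}H$ lifts by [SGA3], IX, 3.6 and 7.1.

\para{3.2}\textit{Kummer models.}\quad
Write $O_n=O[w]$ and $K_n=K(w)$, where $w^n=t$. The group scheme $\mu_n$ acts on these rings.
We allow $n$ to be divisible by the residue characteristic.

\para{3.2.1 Lemma.}\textit{Let $f$ be a $\Gamma$-stable facet. For some $n$ there are a semisimple
$O$-group $H$ with an action of $\mu_n$, and an equivariant isomorphism $G_{K_n}\simeq H_{K_n}$, such that}

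(i) \textit{$\cG_f(O)=H(O_n)^{\mu_n}$;}

(ii) \textit{$\cM=H^{\mu_n}$ is a reductive $O$-group with special fiber $M_f$;}

(iii) \textit{the centralizer in $H$ of a maximal torus of $\cM$ is a torus.}

\pf Over $\breve K$, the group $G$ is the twist of a pinned split group $G_0$ by the Kummer torsor of
$t$ and a pinned action $\sigma$ of $\mu_e$. We may choose the pinning so that the barycenter $x$ of $f$
lies in the standard apartment. Then $x$ differs from the Chevalley point by $\lambda/n$, where
$e\mid n$ and $\lambda$ is a $\sigma$-invariant cocharacter.

In the building over $\breve K(w)$ the point $x$ is hyperspecial. Conjugation by $\lambda(w)^{\pm1}$
identifies its group scheme with $G_0$ over $\breve O[w]$. The action of $\mu_n$ extends to this group
scheme: an element $\zeta$ acts on $G_0$ by
\begin{equation}
\operatorname{Int}\lambda(\zeta)^{\pm1}\circ\sigma(\zeta^{n/e}).\tag{3.2.2}
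\end{equation}
Since $x$ is fixed by $\Gamma$, this equivariant group scheme descends to $O_n$. Now 3.1(b) gives $H$.

Fixed point schemes of $\mu_n$ in smooth schemes are smooth ([CGP], A.8.10). Thus
$(R_{O_n/O}H)^{\mu_n}$ is a smooth affine model of $G$. Its group of $\breve O$-points is the stabilizer
of $x$, so it is $\cG_f$. This proves (i). Its special fiber is the semidirect product of
$\cM_\kappa$ and a split unipotent group, so $\cM_\kappa$ is connected. The generic fiber $\cM_K$ is
connected by Steinberg's theorem on fixed points in simply connected groups. Both fibers
are reductive by [CGP], A.8.12, and (ii) follows.

Finally, let $T_0$ be the maximal torus of the pinning. By (3.2.2), $T_0^\sigma$ is a maximal torus
of $\cM_\kb$, and its centralizer is $T_0$. This proves (iii).\qed

\para{3.3 Lemma.}\textit{Assume that $\kappa$ is infinite. Then the kernel of
$H(O_n)^{\mu_n}\to H(\kappa)$ is contained in $RG(K)$.}

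\pf For $i\ge1$ let $N_i\subset H(O_n)^{\mu_n}$ consist of the elements congruent to $1$ modulo $w^i$.
By the lifting argument of 3.1.1,
\[
N_i/N_{i+1}=\mathfrak h_i:=(\operatorname{Lie}H_\kappa\otimes w^i)^{\mu_n}.
\]
Since $RG(K)$ is open, it suffices to show that $RG(K)\cap N_i$ maps onto $\mathfrak h_i$ for each $i$.
Choose a maximal torus $\cS\subset\cM$, and set $\cT=Z_H(\cS)$. We have
$\mathfrak h_i=\mathfrak h_i^{\cS}\oplus\mathfrak h_i'$, where $\mathfrak h_i'$ is the part of non-zero weight.

Write $\cS$ as a quotient of a quasi-trivial $O$-torus. The images $s$ of the $O$-points of that
torus are $R$-trivial, and their reductions are Zariski dense in $\cS_\kappa$. For $g\in N_i$ the
commutator $sgs^{-1}g^{-1}$ is $R$-trivial, and its class is $(\operatorname{Ad}s-1)\bar g$. These classes
generate the group $\mathfrak h_i'$.

The summand $\mathfrak h_i^{\cS}$ is the image of $T(K)\cap N_i$, where $T\subset G$ is the twist of the torus
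$\cT$. The action of $\mu_n$ on $\cT$ factors through its maximal \'etale quotient $\mu_m$. Hence
$T(K)\cap N_1$ is the group of $\mu_m$-invariants in the kernel of $\cT(O_m)\to\cT(\kappa)$, and this
kernel is uniquely $m$-divisible. So any $g\in T(K)\cap N_1$ can be written as
$g=h^m=N_{K_m/K}(h)$ with $h\in T(K)\cap N_1$. Let $L/K_m$ be an unramified extension splitting
$\cT$. By Hensel's lemma, $h$ is a norm from $T(L)$ to $T(K_m)$. Thus $g$ comes from a $K$-point of
the quasi-trivial torus $R_{L/K}T_L$, and is $R$-trivial.\qed

\para{3.4}\textit{Known results.}\quad We shall use the following three theorems.

(a) Let $H$ be a simply connected semisimple $O$-group, and let $U^\pm$ be the unipotent radicals
of opposite minimal parabolic $O$-subgroups. Then
$H(K)=\langle U^+(K),U^-(K)\rangle\cdot H(O)$. See [Gi3], Lemme 4.5, for the isotropic factors; for
an anisotropic factor one has $H(K)=H(O)$.

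(b) Let $H$ be absolutely almost simple and simply connected over a non-archimedean local
field $\kappa$. If $H$ is isotropic, then $H(\kappa)$ is generated by $U^\pm(\kappa)$ [PR]. Otherwise
$H=\mathrm{SL}_1(A)$ for a division algebra $A$, by Kneser and Bruhat--Tits, and
$H(\kappa)=[A^\times,A^\times]$ [NM].

(c) \textit{The norm principle of Gille and Merkurjev} ([Me], Theorem 3.9). If $\mu\colon H\to T$ is a
homomorphism from a reductive $K$-group to a torus, and $L/K$ is finite, then
$N_{L/K}\,\mu(RH(L))\subset\mu(RH(K))$.

\para{3.5 Proposition.}\textit{Assume that $\kappa$ is a non-archimedean local field. Let $\cM$ be a
reductive $O$-group whose special fiber has a quasi-trivial extension. Then
$\cM(O)\subset R\cM(K)$.}

\pf We first show that $H(K)=RH(K)$ for every simply connected semisimple $O$-group $H$. By Weil
restriction we may assume that $H$ is absolutely almost simple. The kernel of
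$H(O)\to H(\kappa)$ is $R$-trivial by Lemma 3.3 with $n=1$. The generators of $H(\kappa)$ in 3.4(b) lift
to $R$-trivial elements of $H(O)$, because $U^\pm$ and the unit group of an algebra are rational
varieties. Now apply 3.4(a).

Lift the quasi-trivial extension to an extension $\widehat\cM$ of $\cM$ over $O$. It comes with a
homomorphism
\[
\mu\colon\widehat\cM\to\mathcal P=\textstyle\prod_jR_{O_j/O}\Gm
\]
with kernel $\cM^\ssc$, where the $O_j$ are the valuation rings of unramified extensions $K_j/K$.
The map $\widehat\cM(O)\to\cM(O)$ is surjective, and we have just seen that $\cM^\ssc(K)$ is
$R$-trivial. So it suffices to prove that $\mu(R\widehat\cM(K))$ contains each $O_j^\times$.

Let $L/K_j$ be a finite unramified extension over which $\cM$ is quasi-split. The inclusion
$K_j\subset L$ defines a cocharacter $\nu$ of $\mathcal P_L$, and $N_{L/K}(\nu(c))=N_{L/K_j}(c)$ for
$c\in L^\times$. The coroot lattice of a maximal torus in a Borel $L$-subgroup is a permutation
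module, so its $H^1$ vanishes. Hence $\nu$ lifts to a cocharacter of $\widehat\cM_L$, and
$\nu(c)\in\mu(R\widehat\cM(L))$. By 3.4(c), $N_{L/K_j}(c)\in\mu(R\widehat\cM(K))$. As $L$ varies, the
norms of units generate $O_j^\times$, by Corollary 1.4(ii) and Hensel's lemma.\qed

\para{3.6 Theorem.}\textit{If $\kappa$ is a non-archimedean local field, then $G(K)=RG(K)$.}

\pf The group $G(K)$ is generated by the groups $\cG_f(O)$. With the notation of 3.2.1 and 3.3,
we have $\cG_f(O)=N_1\cdot\cM(O)$ and $\cM_K\subset G$. The first factor is $R$-trivial by Lemma 3.3.
The second is $R$-trivial by Corollary 2.4 and Proposition 3.5.\qed

\section*{4\quad Weak approximation}

\para{4.1 Proposition.}\textit{Let $G$ be a simply connected semisimple group over any field $F$ of
characteristic $0$. Let $K_1,\dots,K_r$ be the completions of $F$ at inequivalent discrete
valuations. Then the closure of $G(F)$ in $\prod_iG(K_i)$ contains $\prod_iRG(K_i)$.}

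\pf The closure is a subgroup, so it suffices to treat $(g,1,\dots,1)$, where $g\in RG(K)$ and
$K=K_1$. We shall construct an open subset $W^\circ$ of an affine space over $F$ and an
$F$-morphism $\varphi\colon W^\circ\to G$ with
\[
1\in\varphi(W^\circ(F)),\qquad g\in\varphi(W^\circ(K)).
\]
Weak approximation in $W^\circ$ then finishes the proof.

Write $g=\gamma(0)$ with $\gamma\in G(K(x))$ and $\gamma(\infty)=1$. Let $L_j=K(a_j)$ be the residue fields of
the poles of $\gamma$, where $a_j$ is the value of $x$ at the $j$-th pole. The algebraic closure of
$F$ in $L_j$ is henselian and dense in $L_j$. So its points are dense in the $L_j$-points of any
smooth $F$-variety. Apply this to the variety of pairs of opposite parabolic subgroups. We
get a finite extension $F_j\subset L_j$ of $F$, with $KF_j=L_j$, and opposite parabolic subgroups of
$G_{F_j}$ that are minimal over $L_j$. Identify their unipotent radicals $U_j^\pm$ with affine
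spaces, the unit being the origin.

Put $\pi=x-a_j$. By 3.4(a) we have $\gamma\in u_j\,G(L_j[[\pi]])$, where $u_j$ is a product of elements
of $U_j^\pm(L_j(\!(\pi)\!))$. The subgroup $G(L_j[[\pi]])$ is open, so we may assume that the
coordinates of these elements are Laurent polynomials in $\pi$. Replace their finitely many
coefficients by variables. This gives an affine space $V_j$ over $F_j$ and an element
\[
\mathbf u_j\in G\bigl(F_j[V_j][\pi^{\pm1}]\bigr),
\]
which equals $1$ at the origin and $u_j$ at some point $v_j\in V_j(L_j)$.

Denote by $\theta_j$ the coordinate on the first factor of $\mathbf A^1\times V_j$. Let
\[
W\subset\textstyle\prod_jR_{F_j/F}(\mathbf A^1\times V_j)
\]
be the open subset on which $q(x)=\prod_jN_{F_j/F}(x-\theta_j)$ is separable and $q(0)\ne0$. The
divisor $Z=\{q=0\}\subset\PP^1_W$ is isomorphic to $\coprod_jW_{F_j}$, and $\pi=x-\theta_j$ is a formal
parameter along its $j$-th part. By Beauville--Laszlo gluing there is a $G$-torsor $\mathcal E$ on
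$\PP^1_W$ with a section $e$ outside $Z$, such that $e\,\mathbf u_j$ is regular along the $j$-th part
of $Z$.

Since $H^1(\PP^1,\mathcal O)=0$, the trivial torsor on $\PP^1$ is rigid, and its automorphisms are
constant. Hence the points of $W$ at which $\mathcal E$ is geometrically trivial form an open subset
$W^\circ$, over which $\mathcal E$ has a unique section $e'$ with $e'(\infty)=e(\infty)$. Define $\varphi$ by
$e'(0)=e(0)\,\varphi$.

At an $F$-point of $W$ whose $V_j$-coordinates vanish we have $e'=e$, so $\varphi=1$. On the other
hand, $L_j$ is a direct factor of $F_j\otimes_FK$. Consider the $K$-point of $W$ with component
$(a_j,v_j)$ on this factor, and components $(a,0)$, for sufficiently general $a$, on the other
factors. At this point $e\gamma$ is a regular section of $\mathcal E$ on all of $\PP^1_K$. So the point
lies in $W^\circ$, we have $e'=e\gamma$, and $\varphi=\gamma(0)=g$.\qed

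\para{4.2 Theorem.}\textit{Let $F=k(X)$ be as in the Introduction, and let $G$ be a simply
connected semisimple $F$-group. For every finite set $\Sigma$ of closed points of $X$, the group
$G(F)$ is dense in $\prod_{v\in\Sigma}G(F_v)$.}

\pf The residue field of $F_v$ is a $p$-adic field. It has characteristic $0$, so all finite
extensions of $F_v$ are tamely ramified. The group $G_{F_v}$ is a product of Weil restrictions of
absolutely almost simple groups, and Theorem 3.6 gives $G(F_v)=RG(F_v)$. Now apply
Proposition 4.1.\qed

\section*{5\quad The Rost invariant over $p$-adic function fields}

Let $F=k(X)$, and let $G$ be an absolutely almost simple, simply connected $F$-group.
Tameness of $G$ was defined in the Introduction. It is preserved under twisting by a
$G$-torsor, since this changes neither the outer Galois action nor the Tits algebras.

The absolute Galois group of $F_v^\tr$ is a pro-$p$ group. So $G$ is tame whenever $p$ divides
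neither the order of the outer Galois action nor the exponents of the Tits algebras. This
covers the cases listed in Theorem B.

\para{5.1 Lemma.}\textit{If $G$ is tame and $v$ is divisorial, then $G$ splits over $F_v^\tr$.}

\pf We may assume that $v$ has residue characteristic $p$. The absolute Galois group of
$L=F_v^\tr$ is a pro-$p$ subgroup of that of $k^{\mathrm{nr}}(X)$, so $\operatorname{cd}L\le2$. As its Tits class
vanishes, $G_L$ is the twist of a split simply connected group $G_0$ by a $G_0$-torsor.

We claim that $H^1(L,G_0)=1$. If $G_0$ is not of type $E_8$, this is a known case of Serre's
Conjecture II ([BP], [Gi2]). Suppose that $G_0$ is of type $E_8$. Every torsor is split by an
extension whose degree involves only the primes $2,3,5$ [Tit], which settles the case $p>5$.
For $p\le5$, a torsor over a field of cohomological dimension $\le2$ is trivial if it is split
by a cyclic extension of degree $p$ ([Gi2], \S III.2). Every finite extension of $L$ is a tower
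of such extensions, and the claim follows by induction.\qed

\para{5.2 Proposition.}\textit{Let $R$ be a complete regular local ring of dimension $2$ and
characteristic $0$, with parameters $s,t$. Let $K_s$ and $K_t$ be the completions of its field of
fractions at $(s)$ and $(t)$. Let $G$ be an absolutely almost simple, simply connected group
scheme over $R[1/st]$ which splits over $K_s^\tr$ and $K_t^\tr$. If a $G$-torsor $E$ over $R[1/st]$ is
trivial over $K_s$ and $K_t$, then it is trivial.}

\pf Let $n$ be a common multiple of the integers given by Lemma 3.2.1 for $K_s$ and $K_t$. Set
\[
A=R[u,w]/(u^n-s,\ w^n-t),\qquad D=\mu_n\times\mu_n.
\]
An element $\zeta=(\zeta_1,\zeta_2)$ of $D$ acts by $(u,w)\mapsto(\zeta_1u,\zeta_2w)$. The ring $A$ is regular
and local, with the same residue field $\mathbf F$ as $R$.

Pull back $G$ and $E$ to $A[1/uw]$. At the generic points of $u=0$ and $w=0$, glue $G$ to the
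Kummer models, and glue $E$ to the trivial torsors using its points over $K_s$ and $K_t$
([BLR], 6.2, D.4). We get a $D$-equivariant semisimple group and an equivariant torsor on the
punctured spectrum of $A$.

On a regular scheme of dimension $2$, semisimple groups and torsors under them extend uniquely
across closed points, by [CTS], 6.13, and purity of the branch locus. The actions extend too,
since $D$ is flat and the schemes concerned are affine. By 3.1(b) the extended group is $H_A$,
where $H$ is a semisimple $R$-group with an action of $D$. We keep the name $E$ for the extended
torsor.

We now determine the fiber $E_{\mathbf F}$. The ring $\bar A=A/(w)$ is a discrete valuation ring with
uniformizer $u$. By construction, $E$ has an invariant section $z$ over $\bar A[1/u]$. Consider the
regular surface
\[
Y=\operatorname{Spec}\bar A[a,b]/(ab-u).
\]
Let $D$ act on $a$ as on $u$, and trivially on $b$. Let $\Gm$ act on $a$ and $b$ with weights $1$ and
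$-1$, and trivially on $\bar A$ and $H$. Take the pull-back of $E$ on $\{b\ne0\}$ and the trivial torsor
on $\{a\ne0\}$, and glue them by $z$. The result extends across the origin to a
$(D\times\Gm)$-equivariant $H$-torsor on $Y$. Let $E_0$ be its fiber at the origin.

By 3.1(a), applied to the graded rings $\mathbf F[a]$ and $\mathbf F[b]$, this torsor is equivariantly constant
on each of the two axes. The point $(a,b)=(0,1)$ is fixed by $D$, so $E_{\mathbf F}\simeq E_0$
compatibly with $D$. The point $(1,0)$ is fixed by $D'=\{(\zeta,\zeta_1^{-1})\}\subset D\times\Gm$, so the unit
section gives a $D'$-fixed point of $E_0(\mathbf F)$.

Use this point to identify $E_0$ with $H_{\mathbf F}$. Then $D'\simeq D$ acts by the given action on
$H_{\mathbf F}$, and $\Gm$ acts by left translation through a cocharacter $\lambda$. The two actions commute,
so $\lambda$ takes values in $H_{\mathbf F}^D$. Consequently $D$ acts on $E_{\mathbf F}\simeq H_{\mathbf F}$ by
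\begin{equation}
\zeta*h=\lambda(\zeta_1)\cdot\zeta(h).\tag{5.2.1}
\end{equation}

Since $H^D$ is smooth and affine, $\lambda$ lifts to a cocharacter of $H^D$ over $R$. Formula (5.2.1)
then defines an equivariant torsor over $A$, which is isomorphic to $E$ by 3.1(a). It has the
invariant section $\lambda(u)$ over $A[1/uw]$, and this section descends to $R[1/st]$.\qed

\para{5.3 Proposition.}\textit{Let $G$ be tame, and let $E$ be a $G$-torsor over $F$. If
$E(F_v)\ne\emptyset$ for all divisorial $v$, then $E(F)\ne\emptyset$.}

\pf By resolution of singularities of excellent surfaces, there is a regular projective model
$\mathcal X$ with a strict normal crossings divisor, containing the closed fiber, outside which $G$
extends to a semisimple group scheme and $E$ to a torsor.

We use the fields of [HH], \S6. For a closed point $P$, the field $F_P$ is the field of fractions
of $\widehat{\mathcal O}_{\mathcal X,P}$. For a branch $\wp$ of the closed fiber at $P$, the field $F_\wp$ is the
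completion of $F_P$ at $\wp$. For an irreducible affine open subset $U$ of the closed fiber, $F_U$ is
the field of fractions of the ring of formal functions along $U$.

At a closed point $P$, choose parameters $s,t\in\mathcal O_{\mathcal X,P}$ such that the divisor is contained in
$st=0$. Each of the corresponding completions of $F_P$ contains a divisorial completion of $F$.
By 5.1 and 5.2 we get $E(F_P)\ne\emptyset$. Moreover, every component of the closed fiber has a dense
open subset $U$ with $E(F_U)\ne\emptyset$, because $E$ has a point over the completion of $F$ at that
component ([HHK], Proposition 5.8).

By [HH], Proposition 6.6, there is a finite morphism from $\mathcal X$ to the projective line such that
the set $\mathcal P$ of closed points above $\infty$ contains all points outside these open subsets, and all
points where components meet. From now on $U$ runs over the components of the complement of
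$\mathcal P$ in the closed fiber. Each branch $\wp$ at a point $P\in\mathcal P$ lies on one such $U$. Choose
$e_P\in E(F_P)$ and $e_U\in E(F_U)$, and write
\[
e_U=e_P\,g_\wp,\qquad g_\wp\in G(F_\wp).
\]

The residue field of $F_\wp$ is a local field, and $G$ splits over $F_\wp^\tr$ by Lemma 5.1.
Hence $G(F_\wp)=RG(F_\wp)$ by Theorem 3.6. By Proposition 4.1, applied over each $F_P$, the
group $\prod_PG(F_P)$ is dense in $\prod_\wp G(F_\wp)$. On the other hand, for any reductive group
the set
\[
\textstyle\prod_PG(F_P)\cdot\prod_UG(F_U)
\]
contains a neighborhood of $1$ in $\prod_\wp G(F_\wp)$. This is [GP], Proposition 3.7(1), applied to
the Weil restriction to the projective line as in [GP], \S4. It follows that this set is the
whole group.

Thus $g_\wp=g_Pg_U$ for all $\wp$, with $g_P\in G(F_P)$ and $g_U\in G(F_U)$. The points $e_Pg_P$ and
$e_Ug_U^{-1}$ agree in each $E(F_\wp)$. Since $E$ is affine and $F$ is the inverse limit of our system
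of fields ([HH], Proposition 6.3), they come from an $F$-point.\qed

\para{5.4 Theorem.}\textit{If $G$ is tame, then $r_G\colon H^1(F,G)\to H^3(F,\Q/\Z(2))$ is injective.}

\pf Twisting by a class $\eta$ changes the Rost invariant by the constant $r_G(\eta)$ ([Gi1],
Lemme 7), and preserves tameness. So it suffices to show that the kernel is trivial.

Let $r_G(\xi)=0$, and let $v$ be divisorial. The residue field of $v$ is a $p$-adic field or a global
function field, hence arithmetic. By Lemma 5.1, both $G$ and ${}_\xi G$ split over $F_v^\tr$. By
Theorem 2.7, $\xi$ is trivial over $F_v$. By Proposition 5.3, $\xi=1$.\qed

\para{5.5 Corollary.}(i) \textit{For every $p$, two $F$-groups of the same type $G_2$, $F_4$ or $E_8$ are
isomorphic if and only if their Rost invariants are equal.}

(ii) \textit{Let $G$ be tame, and let $F_1,\dots,F_r$ be finite extensions of $F$ whose degrees have
greatest common divisor $1$. Then $H^1(F,G)\to\prod_iH^1(F_i,G)$ is injective.}

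\pf In (i), the split group is simply connected and equal to its automorphism group, so
Theorem 5.4 applies to the set of its forms. In (ii), the map
$H^3(F,\Q/\Z(2))\to\prod_iH^3(F_i,\Q/\Z(2))$ is injective by corestriction, and we apply
Theorem 5.4 again.\qed

\bigskip
\begin{center}\textbf{References}\end{center}
\medskip

\begin{list}{}{\setlength{\leftmargin}{4.5em}\setlength{\labelwidth}{4em}
\setlength{\labelsep}{0.5em}\setlength{\itemsep}{3pt}\setlength{\parsep}{0pt}}

\item[{[AHH]}] Alper, J., Heinloth, J., Halpern-Leistner, D.: Cartan--Iwahori--Matsumoto decompositions for reductive groups. Pure Appl. Math. Q. \textbf{17} (2021).

\item[{[BS]}] Balaji, V., Seshadri, C. S.: Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface. J. Algebraic Geom. \textbf{24} (2015).

\item[{[BP]}] Bayer-Fluckiger, E., Parimala, R.: Galois cohomology of the classical groups over fields of cohomological dimension $\le2$. Invent. Math. \textbf{122} (1995).

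\item[{[Bl]}] Bloch, S.: A note on Gersten's conjecture in the mixed characteristic case. Contemp. Math. \textbf{55}, Part I (1986).

\item[{[Bo1]}] Borovoi, M.: Non-abelian hypercohomology of a group with coefficients in a crossed module, and Galois cohomology. arXiv:2606.07768.

\item[{[Bo2]}] Borovoi, M.: Abelianization of the second nonabelian Galois cohomology. Duke Math. J. \textbf{72} (1993).

\item[{[BLR]}] Bosch, S., L\"utkebohmert, W., Raynaud, M.: N\'eron Models. Berlin: Springer 1990.

\item[{[BT]}] Bruhat, F., Tits, J.: Groupes r\'eductifs sur un corps local II. Publ. Math. IH\'ES \textbf{60} (1984).

\item[{[BD]}] Brylinski, J.-L., Deligne, P.: Central extensions of reductive groups by $\mathbf K_2$. Publ. Math. IH\'ES \textbf{94} (2001).

\item[{[CT]}] Colliot-Th\'el\`ene, J.-L.: R\'esolutions flasques des groupes lin\'eaires connexes. J. reine angew. Math. \textbf{618} (2008).

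\item[{[CTPS]}] Colliot-Th\'el\`ene, J.-L., Parimala, R., Suresh, V.: Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves. Comment. Math. Helv. \textbf{87} (2012).

\item[{[CTS]}] Colliot-Th\'el\`ene, J.-L., Sansuc, J.-J.: Fibr\'es quadratiques et composantes connexes r\'eelles. Math. Ann. \textbf{244} (1979).

\item[{[CGP]}] Conrad, B., Gabber, O., Prasad, G.: Pseudo-reductive Groups, 2nd ed. Cambridge University Press 2015.

\item[{[SGA3]}] Demazure, M., Grothendieck, A.: Sch\'emas en groupes. Lecture Notes in Math. 151--153. Berlin: Springer 1970.

\item[{[EKLV]}] Esnault, H., Kahn, B., Levine, M., Viehweg, E.: The Arason invariant and mod 2 algebraic cycles. J. Amer. Math. Soc. \textbf{11} (1998).

\item[{[FP]}] Fedorov, R., Panin, I.: A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields. Publ. Math. IH\'ES \textbf{122} (2015).

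\item[{[Gi1]}] Gille, P.: Invariants cohomologiques de Rost en caract\'eristique positive. $K$-Theory \textbf{21} (2000).

\item[{[Gi2]}] Gille, P.: Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\le2$. Compositio Math. \textbf{125} (2001).

\item[{[Gi3]}] Gille, P.: Le probl\`eme de Kneser--Tits. Ast\'erisque \textbf{326} (2009).

\item[{[Gi4]}] Gille, P.: Semi-simple groups that are quasi-split over a tamely-ramified extension. Rend. Semin. Mat. Univ. Padova \textbf{140} (2018).

\item[{[GP]}] Gille, P., Parimala, R.: A local-global principle for twisted flag varieties. arXiv:2301.07572.

\item[{[GA]}] Gonz\'alez-Avil\'es, C. D.: Quasi-abelian crossed modules and nonabelian cohomology. J. Algebra \textbf{369} (2012).

\item[{[HS]}] Harari, D., Szamuely, T.: Local-global questions for tori over $p$-adic function fields. arXiv:1307.4782.

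\item[{[HH]}] Harbater, D., Hartmann, J.: Patching over fields. Israel J. Math. \textbf{176} (2010).

\item[{[HHK]}] Harbater, D., Hartmann, J., Krashen, D.: Local-global principles for torsors over arithmetic curves. Amer. J. Math. \textbf{137} (2015).

\item[{[Hu]}] Hu, Y.: Hasse principle for simply connected groups over function fields of surfaces. arXiv:1203.1075.

\item[{[HT]}] Hu, Y., Tian, Y.: Trivialit\'e des groupes de Whitehead r\'eduits avec applications \`a l'approximation faible et l'approximation forte. arXiv:2401.05017.

\item[{[Me]}] Merkurjev, A. S.: A norm principle for algebraic groups. St. Petersburg Math. J. \textbf{7} (1996).

\item[{[NM]}] Nakayama, T., Matsushima, Y.: \"Uber die multiplikative Gruppe einer $p$-adischen Divisionsalgebra. Proc. Imp. Acad. Tokyo \textbf{19} (1943).

\item[{[PPS]}] Parimala, R., Preeti, R., Suresh, V.: Local-global principle for reduced norms over function fields of $p$-adic curves. Compos. Math. \textbf{154} (2018).

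\item[{[PS]}] Parimala, R., Suresh, V.: Rost injectivity for classical groups over function fields of curves over local fields. arXiv:2410.15598.

\item[{[PR]}] Prasad, G., Raghunathan, M. S.: On the Kneser--Tits problem. Comment. Math. Helv. \textbf{60} (1985).

\item[{[Pr]}] Preeti, R.: Classification theorems for Hermitian forms, the Rost kernel and Hasse principle over fields with $\mathrm{cd}_2(k)\le3$. J. Algebra \textbf{385} (2013).

\item[{[Tia]}] Tian, Y.: Obstructions to weak approximation for reductive groups over $p$-adic function fields. arXiv:1904.05225.

\item[{[Tit]}] Tits, J.: Sur les degr\'es des extensions de corps d\'eployant les groupes alg\'ebriques simples. C. R. Acad. Sci. Paris \textbf{315} (1992).

\end{list}

\end{document}
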